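\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\supp}{supp}
\newcommand{\cs}{\ensuremath{C^{*}}}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\set}[1]{\{\,#1\,\}}

\begin{document}

\title[Baggett's Conjecture]{Baggett's Conjecture and the Topology of the Mackey Machine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baggett's conjecture of 1968 says that the convergence of representations induced from stability groups is governed by limits of the inducing data in Fell's subgroup-representation topology. We prove the conjecture for tempered representations and arbitrary actions of second countable exact locally compact groups. We also prove it for all representations when the action is algebraic over a local field of characteristic zero. In general the conjecture is false: we construct a regular semidirect product for which limits of inducing data do not determine the topology of the unitary dual.
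\end{abstract}

\maketitle

\section{Introduction}

Suppose that a locally compact group $G$ acts on a locally compact space $X$. A point $x\in X$ and an irreducible representation of its stability group $G_x$ induce an irreducible representation of $C_0(X)\rtimes G$. If the orbits are locally closed, then by the work of Mackey and Glimm \cite{gli} there are no others. If $G$ is amenable, then the kernels of these representations exhaust the primitive ideal space. This was conjectured by Effros and Hahn \cite{eh} and proved by Sauvageot \cite{sau} and Gootman and Rosenberg \cite{gr}. Building on Renault's work \cite{ren}, Ionescu and Williams extended it to groupoids \cite{iw}. These theorems supply the points of the primitive ideal space. To know the ideal lattice one also needs the topology, and this problem is one of the motivations given in \cite{iw}.

The difficulty is that stability groups vary discontinuously. Fell introduced a topology on pairs consisting of a subgroup and a representation of it, and proved that induction is continuous \cite{fell}. Baggett proved a converse for semidirect products of abelian groups by compact groups, and conjectured that limits of inducing data describe the topology in general \cite[Conjecture~2]{bag}; see also the discussion in \cite{cn2}. Descriptions of the topology are known for continuously varying stability groups \cite{gli}, for abelian groups \cite{wil81}, and for proper actions \cite{ee}. Following work of van Wyk and Williams \cite{vww}, Christensen and Neshveyev obtained one for amenable \'etale groupoids whose isotropy groups are abelian \cite{cn1} or of local polynomial growth \cite{cn2}. The general problem is listed as open in \cite{cn3}, even in the amenable \'etale case.

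Our main theorem proves Baggett's conjecture for tempered representations of all exact groups. There is no assumption on the action or on the stability groups, and $G$ need not be discrete or amenable. We then show that the conjecture fails without temperedness, even for a semidirect product $N\rtimes K$ with $N$ abelian and all orbits in $\widehat N$ compact. For algebraic actions over local fields of characteristic zero we show that temperedness is not needed.

Section~\ref{sec:results} contains the statements and an outline of the argument. The main theorem is proved in Section~\ref{sec:proof}. Algebraic actions are treated in Section~\ref{sec:alg}, and the counterexamples in Section~\ref{sec:counter}. Locally compact groups and spaces are second countable and Hausdorff. Representations act on separable Hilbert spaces, apart from the direct sums used to express weak containment, which we denote by $\prec$. Representations of crossed products are nondegenerate. Our general references are \cite{dix} and \cite{wil}.

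\section{The Main Results}
\label{sec:results}

Let $\Sub(G)$ be the compact space of closed subgroups of $G$, and fix a continuous choice of left Haar measures $\beta^H$ \cite[Appendix~H]{wil}. Put
\[
S=S_X=\set{(x,H)\in X\times\Sub(G):H\subset G_x}.
\]
This is a locally compact $G$-space, and its projection onto $X$ is proper. For $\sigma=(x,H)$ we write $H_\sigma=H$. Note that $H_\sigma$ fixes $\sigma$.

Let $\cs(\Sigma)$ be the \cs-algebra of the group bundle $\Sigma=\set{(\sigma,h):h\in H_\sigma}$, as in \cite{fell,ren,iw}. We use the usual group algebra involution on each fibre. A unitary representation $\rho$ of $H_\sigma$ gives a representation
\[
(\sigma,\rho)(F)=\int_{H_\sigma}F(\sigma,h)\rho(h)\,d\beta^{H_\sigma}(h),
\qquad F\in C_c(\Sigma).
\]
The spectrum of $\cs(\Sigma)$ consists of the \emph{triples} $t=(x,H,\rho)$ with $\rho$ irreducible, and its Jacobson topology is Fell's topology. There is a strongly continuous action $\alpha$ of $G$ on $\cs(\Sigma)$ such that $t\circ\alpha_s^{-1}$ is
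\[
s\cdot t=\bigl(s\cdot x,\ sHs^{-1},\ \rho(s^{-1}\,\cdot\,s)\bigr).
\]

For $h\in H$ put $\gamma(h)=(\Delta_H(h)/\Delta_G(h))^{1/2}$. This is continuous on $\Sigma$ and invariant under conjugation. We realize $\Ind_H^G\rho$ on functions $\xi\colon G\to\HH_\rho$ satisfying $\xi(gh)=\gamma(h)\rho(h)^{-1}\xi(g)$. The formulas
\[
(M(f)\xi)(g)=f(g\cdot\sigma)\xi(g),\qquad (U_s\xi)(g)=\xi(s^{-1}g)
\]
define a representation $\Ind(\sigma,\rho)$ of $C_0(S)\rtimes G$, and hence one of $C_0(X)\rtimes G$. It depends only on the orbit of $(\sigma,\rho)$. By Fell's continuity theorem, $t\prec\{t_i\}$ implies $\Ind t\prec\{\Ind t_i\}$; see \cite[Theorem~4.2]{fell} and \cite[\S2]{vww}.

We write $\pi_n\to\pi$ if $\pi$ is weakly contained in every subsequence of $(\pi_n)$. Equivalently, $\|\pi(a)\|\le\liminf\|\pi_n(a)\|$ for all $a$. For irreducible representations this is convergence in the Jacobson topology.

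Let $x\in X$ and $\tau\in\widehat{G_x}$. A sequence of triples $(t_n)$ satisfies \emph{Baggett's condition at $(x,\tau)$} if every subsequence has a further subsequence along which, for suitable $s_n\in G$,
\begin{equation}\label{eq:baggett}
s_n\cdot t_n\to(x,H,\rho)\quad\text{for a triple with}\quad
\tau\prec\Ind_H^{G_x}\rho .
\end{equation}
By Fell's theorem and induction in stages, this condition implies that
\begin{equation}\label{eq:conv}
\Ind t_n\to\Ind(x,G_x,\tau)\quad\text{as representations of }C_0(X)\rtimes G.
\end{equation}
By \emph{Baggett's conjecture} we mean the converse, for triples $t_n=(x_n,G_{x_n},\rho_n)$. A semidirect product $N\rtimes G$ with $N$ abelian is the case $X=\widehat N$.

A representation of a group or of a crossed product is \emph{tempered} if it factors through the reduced \cs-algebra. A group is \emph{exact} if and only if it acts amenably on a compact metrizable space \cite{ad02,bcl}. Amenable groups, almost connected groups, and linear algebraic groups over local fields are exact, as are their closed subgroups.

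\begin{thm}\label{thm:main}
Suppose that an exact locally compact group $G$ acts on a locally compact space $X$. Let $t_n=(x_n,H_n,\rho_n)$ be triples with each $\rho_n$ tempered, and let $x\in X$ and $\tau\in\widehat{G_x}$. Then $\Ind t_n\to\Ind(x,G_x,\tau)$ if and only if $(t_n)$ satisfies Baggett's condition at $(x,\tau)$.
\end{thm}

\begin{remark}
Three special cases should be pointed out.
\begin{enumerate}
\item Suppose that the orbits are locally closed. By exactness and the imprimitivity theorem, the spectrum of $C_0(X)\rtimes_rG$ consists of the $\Ind(x,G_x,\tau)$ with $\tau$ tempered. So Theorem~\ref{thm:main} determines its topology. This covers the tempered dual of every regular semidirect product of an abelian group by an exact group.
\item If $G$ is amenable, then Theorem~\ref{thm:main} and the Effros--Hahn theorem determine $\Prim(C_0(X)\rtimes G)$ as a topological space, for every action.
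\item If $X$ is a point, we obtain a converse to Fell's continuity theorem. If $\Ind_{H_n}^G\rho_n\to\pi\in\widehat G$ with $\rho_n$ tempered and irreducible, then $\pi\prec\Ind_H^G\rho$ for a single subsequential limit $(H,\rho)$ of conjugates of the $(H_n,\rho_n)$.
\end{enumerate}
\end{remark}

The conjecture does not extend to nontempered representations.

\begin{thm}\label{thm:counter}
Let $\Gamma$ be a countable, residually finite, nonamenable group. There are a group $K=C\rtimes\Gamma$ with $C$ compact and an action of $K$ on a countable discrete abelian group $N$ such that all orbits in $\widehat N$ are compact, and there are triples $t_n=(v_n,K_{v_n},1)$ and $t_n'=(v_n,K_{v_n},\tau_n)$ with the following properties.
\begin{enumerate}
\item $\Ind t_n$ converges to the trivial representation of $N\rtimes K$, but Baggett's condition fails.
\item No subsequence of $\Ind t_n'$ converges to the trivial representation.
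\item Along every subsequence, and for all $s_n\in K$, the sequences $s_n\cdot t_n$ and $s_n\cdot t_n'$ have the same limits.
\end{enumerate}
\end{thm}

In view of (3), no other criterion phrased in terms of limits of triples can describe the topology either. If $\Gamma$ is a free group, then $N\rtimes K$ is exact. Exactness cannot be dropped from Theorem~\ref{thm:main} either (Proposition~\ref{prop:nonexact}). On the other hand, the conjecture holds in full for algebraic actions.

\begin{thm}\label{thm:alg}
Let $k$ be a local field of characteristic zero, and let a linear algebraic $k$-group $\mathbf G$ act on a $k$-variety $\mathbf X$. Then Baggett's conjecture holds for the action of $G=\mathbf G(k)$ on $X=\mathbf X(k)$.
\end{thm}

The groups in Theorem~\ref{thm:counter} are not of type I. We do not know whether the conjecture holds for all type I groups, and we do not treat general groupoids.

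Here is an outline of the proof of Theorem~\ref{thm:main}. We extend the limit representation to an irreducible representation $\Pi$ of $C_0(S)\rtimes G$ that is still a limit of the $\Ind t_n$. We restrict $\Pi$ to the subgroups $H_\sigma$ and obtain a representation $r$ of $\cs(\Sigma)$. Its support consists of limits of conjugates of the $t_n$. The task is then to show that $\Pi$ is weakly contained in the representations induced from $\supp r$. This pattern of restricting and inducing comes from \cite{sau,gr,ren,iw}, where the last step uses amenability.

Since $\Pi$ is tempered, it dilates to a representation over $S\times Y$, where $Y$ is an amenable $G$-space. However, the dilation restricts to more representations of the subgroups than $\Pi$ does, and functions on $Y$ mix these with the ones we want. We therefore keep only the functions on $S\times Y$ that commute with the subgroups. The key step, Lemma~\ref{lem:descent}, shows that the resulting $G$-space is still amenable modulo the subgroups. It is in the spirit of Anantharaman-Delaroche's theorem that amenability of an action on a von Neumann algebra is detected on the center \cite{ad82}, and its proof uses Day's convexity argument.

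\section{The Proof of the Main Theorem}
\label{sec:proof}

Exactness is not used until Section~\ref{sec:descent}.

\subsection{Restriction to the Subgroups}

Let $Y$ be a compact $G$-space, possibly a point, and put $W=S\times Y$. By a \emph{kernel} we mean a bounded Borel function on $G\times W$ that vanishes off $D\times W$ for some compact $D\subset G$. If $\Pi=M\rtimes U$ is a representation of $C_0(W)\rtimes G$, we extend $M$ to bounded Borel functions and put $\Pi(a)=\int M(a(s,\cdot))U_s\,ds$ for each kernel $a$. For $F\in C_c(\Sigma)$ and $w=(\sigma,y)$, define
\[
(F\cdot a)(s,w)=\int_{H_\sigma}F(\sigma,h)\gamma(h)\,a(h^{-1}s,h^{-1}\cdot w)\,d\beta^{H_\sigma}(h).
\]
This is a kernel, and it lies in $C_c(G\times W)$ if $a$ does.

A \emph{restriction of $\Pi$ to the subgroups} is a $*$-representation $r$ of $\cs(\Sigma)$ on the space of $\Pi$ such that
\begin{equation}\label{eq:res}
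r(F)\Pi(a)=\Pi(F\cdot a)\qquad\text{for }F\in C_c(\Sigma),\ a\in C_c(G\times W).
\end{equation}
It is unique if it exists. Both sides of \eqref{eq:res} respect bounded pointwise convergence of kernels with a common $D$. Hence \eqref{eq:res} then holds for all kernels. We write $\supp r$ for the closed set of triples weakly contained in $r$.

\begin{lemma}\label{lem:res}
\leavevmode
\begin{enumerate}
\item For each triple $t$, the representation $\Ind t$ of $C_0(S)\rtimes G$ has a restriction, and its support is the closure of $G\cdot t$.
\item If $\Pi\prec\{\Pi_i\}$ and each $\Pi_i$ has a restriction $r_i$, then $\Pi$ has a restriction $r$, and $r\prec\{r_i\}$.
\item Every tempered representation of $C_0(W)\rtimes G$ has a restriction.
\item Every restriction satisfies $U_sr(F)U_s^*=r(\alpha_sF)$, and $M(f)r(F)=r(fF)=r(F)M(f)$ for $f\in C_0(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
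Fix $\sigma\in S$. For a function $\xi$ on $G$, put
\begin{equation}\label{eq:T}
(T_F\xi)(g)=\int_{H_{g\cdot\sigma}}F(g\cdot\sigma,h)\gamma(h)\,\xi(h^{-1}g)\,d\beta^{H_{g\cdot\sigma}}(h).
\end{equation}
Let $\rho$ be any unitary representation of $H_\sigma$. If $\xi$ is in the space of $\Pi=\Ind(\sigma,\rho)$, then $\gamma(h)\xi(h^{-1}g)=\rho(g^{-1}hg)\xi(g)$. Therefore
\begin{equation}\label{eq:pointwise}
(T_F\xi)(g)=(\sigma,\rho)(\alpha_g^{-1}F)\,\xi(g).
\end{equation}
Thus $F\mapsto T_F$ is a representation of $\cs(\Sigma)$. Since $\alpha$ is continuous, $\|T_F\|=\sup_g\|(\sigma,\rho)(\alpha_g^{-1}F)\|$. We have $(\Pi(a)\xi)(g)=\int a(s,g\cdot\sigma)\xi(s^{-1}g)\,ds$, and the substitution $s\mapsto h^{-1}s$ gives $T_F\Pi(a)=\Pi(F\cdot a)$. This proves (1).

For (2), let $B$ be the image of $\bigoplus\Pi_i$. By \eqref{eq:res} and its adjoint, $\bigoplus r_i$ takes values in the multiplier algebra of $B$. Compose it with the canonical extension of $\Pi$.

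For (3), it suffices by (2) to consider the regular representations $\Lambda_w$ on $L^2(G)$, where $w=(\sigma,y)$ and
\[
(\Lambda_w(a)\xi)(g)=\int_G a(s,g\cdot w)\xi(s^{-1}g)\,ds.
\]
The same substitution gives $T_F\Lambda_w(a)=\Lambda_w(F\cdot a)$. The formula $\hat\xi(g)(h)=\gamma(h)^{-1}\xi(gh)$ identifies $L^2(G)$ with the space induced from the regular representation of $H_\sigma$, and it respects \eqref{eq:T}. So $F\mapsto T_F$ is a representation on $L^2(G)$.

Finally, put $(s\cdot a)(g,w)=a(s^{-1}g,s^{-1}\cdot w)$. Part (4) follows from the identities
\[
s\cdot(F\cdot a)=(\alpha_sF)\cdot(s\cdot a),\qquad f(F\cdot a)=(fF)\cdot a=F\cdot(fa).
\]
By \eqref{eq:pointwise} these hold after applying any $\Lambda_w$, and the $\Lambda_w$ separate the points of $C_c(G\times W)$.
\end{proof}

\subsection{The Induced Representation}

Let $Q$ be the space of pairs $(\sigma,gH_\sigma)$. It is the quotient of $S\times G$ by a free and proper action of the open group bundle $\Sigma$, so it is locally compact Hausdorff. We write $Q_\sigma=G/H_\sigma$ for the fibre over $\sigma$, and let $G$ act on $Q$ by
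\[
s\cdot(\sigma,gH_\sigma)=(s\cdot\sigma,\ gH_\sigma s^{-1}).
\]
Notice that $H_\sigma$ acts \emph{trivially} on $Q_\sigma$.

Fix a probability measure $\kappa$ on $G$ equivalent to Haar measure, and let $\nu_\sigma$ be its image in $Q_\sigma$. The map $s\colon Q_\sigma\to Q_{s\cdot\sigma}$ preserves the measure classes. So it induces a canonical unitary $L^2(Q_\sigma,\nu_\sigma)\to L^2(Q_{s\cdot\sigma},\nu_{s\cdot\sigma})$. These unitaries form a Borel cocycle, and they equal the identity when $s\in H_\sigma$.

Now let $\Omega$ be a locally compact $G$-space with a continuous equivariant map $\omega\mapsto\sigma(\omega)$ to $S$. Let $\mu$ be a quasi-invariant probability measure on $\Omega$. A \emph{density} is a measurable family $p=(p_\omega)$ of probability measures $p_\omega\ll\nu_{\sigma(\omega)}$ on $Q_{\sigma(\omega)}$. We say that $(\Omega,\mu)$ is \emph{amenable modulo the subgroups} if
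\begin{equation}\label{eq:reiter}
\inf_p\int_G\int_\Omega\|s_*p_{s^{-1}\cdot\omega}-p_\omega\|\,d\mu(\omega)\,d\kappa(s)=0 .
\end{equation}
The next result is a variant of \cite[Theorem~3.6]{ren}, with the $H_\sigma$ in place of the full stability groups.

\begin{prop}\label{prop:ind}
Suppose that $(\Omega,\mu)$ is amenable modulo the subgroups. Let $(M,U)$ be a covariant representation of $(L^\infty(\Omega,\mu),G)$ with $M$ normal and unital, and let $\Pi$ be the resulting representation of $C_0(S)\rtimes G$. If $\Pi$ has a restriction $r$, then
\begin{equation}\label{eq:goal}
\Pi\prec\set{\Ind t:t\in\supp r}.
\end{equation}
\end{prop}

\begin{proof}
Write the space of $\Pi$ as $\HH=\int^\oplus_\Omega\HH(\omega)\,d\mu(\omega)$, and put
\[
\HH^\natural=\int^\oplus_\Omega\HH(\omega)\otimes L^2(Q_{\sigma(\omega)})\,d\mu(\omega).
\]
A bounded measurable section $\zeta$ of the field $L^2(Q_{\sigma(\omega)})$ gives an operator $J_\zeta\colon\HH\to\HH^\natural$, namely $J_\zeta\xi=\xi\otimes\zeta$. We have $J_{\zeta'}^*J_\zeta=M(\langle\zeta,\zeta'\rangle)$. The formulas
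\[
U^\natural_sJ_\zeta=J_{s\cdot\zeta}U_s,\qquad M^\natural(\varphi)J_\zeta=J_{\varphi\zeta}
\]
define a covariant representation of $(C_0(Q),G)$. (The representation $U^\natural$ is measurable, hence continuous.) Let $\Pi^\natural$ be the representation of $C_0(S)\rtimes G$ obtained from the projection $Q\to S$. Then
\begin{equation}\label{eq:coeff}
J_{\zeta'}^*\Pi^\natural(a)J_\zeta
=\int_GM\bigl(a(s,\cdot)\langle s\cdot\zeta,\zeta'\rangle\bigr)U_s\,ds .
\end{equation}

We first show that $\Pi\prec\Pi^\natural$. Choose densities $p^j$ for which the integrand in \eqref{eq:reiter} tends to zero almost everywhere. Put $\zeta_j(\omega)=(dp^j_\omega/d\nu_{\sigma(\omega)})^{1/2}$. Then $J_{\zeta_j}$ is an isometry. Since $|\sqrt b-\sqrt c|^2\le|b-c|$, we have $\langle s\cdot\zeta_j,\zeta_j\rangle(\omega)\to1$ for almost all $(s,\omega)$. By \eqref{eq:coeff} and dominated convergence, $J_{\zeta_j}^*\Pi^\natural(a)J_{\zeta_j}\to\Pi(a)$ weakly. Hence $\Pi\prec\Pi^\natural$.

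Next we find the restriction of $\Pi^\natural$. Consider only sections $\zeta$ pulled back from bounded Borel sections over $S$. The corresponding vectors $J_\zeta\xi$ are total in $\HH^\natural$. Since $r$ commutes with Borel functions on $S$, the formula $r^\natural(F)J_\zeta=J_\zeta r(F)$ defines a representation $r^\natural\prec r$. For two such sections, the function $\psi(s,\sigma)=\langle s\cdot\zeta,\zeta'\rangle(\sigma)$ satisfies $\psi(hs,\sigma)=\psi(s,\sigma)$ for $h\in H_\sigma$. Therefore $\psi(F\cdot a)=F\cdot(\psi a)$, and
\[
J_{\zeta'}^*\Pi^\natural(F\cdot a)J_\zeta=r(F)\Pi(\psi a)
=J_{\zeta'}^*r^\natural(F)\Pi^\natural(a)J_\zeta .
\]
Thus $r^\natural$ is the restriction of $\Pi^\natural$.

Finally, the map $(\sigma,gH_\sigma)\mapsto g\cdot\sigma$ from $Q$ to $S$ is continuous and $G$-invariant. Its fibre over $\sigma$ is the orbit of $(\sigma,eH_\sigma)$, and this point has stability group $H_\sigma$. Every irreducible representation of $C_0(Q)\rtimes G$ lives on one such fibre. By the imprimitivity theorem, the representation of $C_0(S)\rtimes G$ that it defines is $\Ind t$ for a triple $t$. It follows that $\Pi^\natural$ is weakly equivalent to a family $\set{\Ind t:t\in T}$. By Lemma~\ref{lem:res}(1) and (2), $T\subset\supp r^\natural\subset\supp r$.
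\end{proof}

\begin{lemma}\label{lem:single}
Let $\Pi$ be an irreducible representation of $C_0(S)\rtimes G$ that has a restriction $r$ and satisfies \eqref{eq:goal}. Then $\Pi\prec\Ind t$ for a single $t\in\supp r$.
\end{lemma}

\begin{proof}
Let $I$ be an $\alpha$-invariant ideal of $\cs(\Sigma)$. By Lemma~\ref{lem:res}(4), the essential subspace of $r(I)$ is invariant under $\Pi$. So it is zero or the whole space. Hence if $I_1$ and $I_2$ are invariant ideals not killed by $r$, then $r(I_1I_2)\ne0$. This says that every nonempty invariant open subset of $\supp r$ is dense. Now $\supp r$ is a second countable Baire space, and it is nonempty by \eqref{eq:goal}. So it contains a point $t$ with dense orbit. By Fell's theorem, $\Ind t'\prec\Ind t$ for every $t'\in\supp r$.
\end{proof}

\subsection{Tempered Representations}
\label{sec:descent}

Assume now that $G$ is exact, and let $Y$ be a compact metrizable amenable $G$-space. We use two facts from \cite{ad02}. First, $C_0(S\times Y)\rtimes G$ equals the reduced crossed product. Second, there are functions $m_j\in C_c(Y\times G)$ such that each $m_j^y=m_j(y,\cdot)$ is a probability density on $G$ and
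\[
\epsilon_j(s):=\sup_{y\in Y}\|s\cdot m_j^y-m_j^{s\cdot y}\|_1\to0
\]
uniformly on compact subsets of $G$.

The algebra $C_0(S)\rtimes_rG$ is a subalgebra of $C_0(S\times Y)\rtimes G$, and representations of subalgebras extend after enlarging the space \cite[2.10.2]{dix}. Hence a representation $\Pi$ of $C_0(S)\rtimes G$ is tempered if and only if it has a \emph{dilation}. By this we mean a representation $\widetilde\Pi$ of $C_0(S\times Y)\rtimes G$ that contains $\Pi$ when regarded as a representation of $C_0(S)\rtimes G$.

\begin{prop}\label{prop:tempered}
Every tempered representation $\Pi$ of $C_0(S)\rtimes G$ satisfies \eqref{eq:goal}.
\end{prop}

For the proof, put $W=S\times Y$ and fix a dilation $\widetilde\Pi=M\rtimes U$. Let $\tilde r$ be its restriction. Choose a probability measure $\mu_W$ on $W$ with the same null sets as $M$, and set
\[
\ZZ=\set{f\in L^\infty(W,\mu_W):M(f)\text{ commutes with }\tilde r(\cs(\Sigma))}.
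\]
By Lemma~\ref{lem:res}(4), $\ZZ$ is a $G$-invariant von Neumann subalgebra containing the image of $C_0(S)$. Choose a separable, invariant, weak$^*$ dense \cs-subalgebra of $\ZZ$ on which $G$ acts continuously and which contains that image nondegenerately. Let $\Omega$ be its spectrum. Then $\Omega$ is a $G$-space with a continuous equivariant map to $S$, and $\ZZ=L^\infty(\Omega,\mu)$ with $\mu$ quasi-invariant.

The inclusion of $\ZZ$ in $L^\infty(W,\mu_W)$ is given by a Borel map $q\colon W\to\Omega$ with $q_*\mu_W=\mu$. Almost everywhere, $q$ commutes with the maps to $S$. For each $s$ we have $q(s\cdot w)=s\cdot q(w)$ for almost all $w$.

We give $\Omega*Q=\set{(\omega,z):z\in Q_{\sigma(\omega)}}$ the measure $\int\delta_\omega\times\nu_{\sigma(\omega)}\,d\mu(\omega)$. For $w=(\sigma,y)$, let $n_j^w$ be the image of $m_j^y(g)\,dg$ under $g\mapsto g^{-1}H_\sigma$. Then $n_j^w\ll\nu_\sigma$ and
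\begin{equation}\label{eq:n}
\|s_*n_j^w-n_j^{s\cdot w}\|\le\epsilon_j(s).
\end{equation}
For a bounded Borel function $\theta$ on $\Omega*Q$, define $E_j\theta\in L^\infty(W,\mu_W)$ by
\[
(E_j\theta)(w)=\int\theta(q(w),z)\,dn_j^w(z).
\]

\begin{lemma}\label{lem:commute}
Every weak$^*$ cluster point of the sequence $(E_j\theta)$ belongs to $\ZZ$.
\end{lemma}

\begin{proof}
We may assume that $|\theta|\le1$. Fix $F\in C_c(\Sigma)$ and put
\[
c_j=\bigl\||F|\bigr\|_{\cs(\Sigma)}\cdot\sup\set{\epsilon_j(h^{-1}):(\sigma,h)\in\supp F}.
\]
Then $c_j\to0$, so it suffices to prove that
\begin{equation}\label{eq:comm}
\bigl\|[\tilde r(F),M(E_j\theta)]\bigr\|\le c_j .
\end{equation}

Suppose first that $\theta$ is a continuous function of $z\in Q$ alone. Then $u=E_j\theta$ is continuous on $W$. Since $H_\sigma$ acts trivially on $Q_\sigma$, \eqref{eq:n} gives
\[
|u(h^{-1}\cdot w)-u(w)|\le\epsilon_j(h^{-1})\qquad\text{for }w=(\sigma,y),\ h\in H_\sigma.
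\]
In a regular representation, the commutator of $T_F$ and $u$ is obtained by inserting the factor $u(h^{-1}g\cdot w)-u(g\cdot w)$ into \eqref{eq:T}. Comparing with $T_{|F|}|\xi|$, we see that its norm is at most $c_j$. By the proof of Lemma~\ref{lem:res}, this commutator is a multiplier of the reduced crossed product, and its image under $\widetilde\Pi$ is the commutator in \eqref{eq:comm}. So \eqref{eq:comm} holds in this case.

Next let $\theta(\omega,z)=\sum_i1_{B_i}(\omega)\theta_i(z)$, where the $B_i$ form a finite Borel partition of $\Omega$ and the $\theta_i$ are continuous with $|\theta_i|\le1$. The projections $M(1_{B_i}\circ q)$ are orthogonal and commute with $\tilde r$ and $M$. So \eqref{eq:comm} holds again.

A general $\theta$ is an almost everywhere limit of such functions $\theta_l$. Since $n_j^w\ll\nu_\sigma$, we have $E_j\theta_l\to E_j\theta$ boundedly almost everywhere. Thus \eqref{eq:comm} passes to the limit.
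\end{proof}

\begin{lemma}\label{lem:descent}
The space $(\Omega,\mu)$ is amenable modulo the subgroups.
\end{lemma}

\begin{proof}
Suppose that the infimum in \eqref{eq:reiter} is $\delta>0$. The differences $s_*p_{s^{-1}\cdot\omega}-p_\omega$ form a convex subset of the real space $L^1(G\times(\Omega*Q))$, at distance $\delta$ from zero. By the Hahn--Banach theorem there is a real Borel function $\theta(s,\omega,z)$, with $|\theta|\le1$, whose pairing with each of them is at least $\delta$.

Let $D(s,\omega)$ be a Borel Radon--Nikodym derivative, so that
\begin{equation}\label{eq:rn}
\int_\Omega f(s\cdot\omega)D(s,\omega)\,d\mu(\omega)=\int_\Omega f\,d\mu .
\end{equation}
Put
\[
\Theta(\omega,z)=\int_G\bigl(D(s,\omega)\theta(s,s\cdot\omega,s\cdot z)-\theta(s,\omega,z)\bigr)\,d\kappa(s).
\]
Then $|\Theta|$ is bounded by the $\mu$-integrable function $1+\int D(s,\omega)\,d\kappa(s)$. Moreover, $\iint\Theta\,dp_\omega\,d\mu(\omega)\ge\delta$ for every density $p$.

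Let $\vartheta(\omega)$ be the $\nu_{\sigma(\omega)}$-essential infimum of $\Theta(\omega,\cdot)$. Take for $p_\omega$ the normalized restriction of $\nu_{\sigma(\omega)}$ to the set where $\Theta(\omega,\cdot)<\vartheta(\omega)+\eta$, and let $\eta\to0$. This gives $\int\vartheta\,d\mu\ge\delta$. Since $n_j^w\ll\nu_\sigma$, it follows that
\[
\delta\le\int_W\int\Theta(q(w),z)\,dn_j^w(z)\,d\mu_W(w)\qquad\text{for all }j.
\]
Put $u_j(s,\cdot)=E_j(\theta(s,\cdot,\cdot))$. Using \eqref{eq:n} and the equivariance of $q$, we get
\[
\delta\le\int_G\int_W\bigl(D(s,q(w))\,u_j(s,s\cdot w)-u_j(s,w)\bigr)\,d\mu_W(w)\,d\kappa(s)+\int_G\epsilon_j\,d\kappa .
\]
The last term tends to zero. The double integral is a weak$^*$ continuous functional of $u_j\in L^\infty(G\times W)$. So its value at a weak$^*$ cluster point $u$ of $(u_j)$ is at least $\delta$.

For $\varphi\in L^1(G,\kappa)$ we have
\[
\int_G\varphi(s)u_j(s,\cdot)\,d\kappa(s)=E_j\Bigl(\int_G\varphi(s)\theta(s,\cdot,\cdot)\,d\kappa(s)\Bigr).
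\]
By Lemma~\ref{lem:commute}, $\int\varphi(s)u(s,\cdot)\,d\kappa(s)\in\ZZ$ for every $\varphi$. Hence $u(s,w)=v(s,q(w))$ almost everywhere for some $v\in L^\infty(G\times\Omega)$. But then the double integral vanishes at $u$, by \eqref{eq:rn}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tempered}]
Let $r$ be the restriction of $\Pi$, and put $I=\ker r$. This ideal is $\alpha$-invariant. Let $\HH_0$ be the space of vectors killed by $\tilde r(I)$. By \eqref{eq:res}, $\tilde r$ agrees with $r$ on the space of $\Pi$, so that space lies in $\HH_0$.

The space $\HH_0$ is invariant under $U$ and $\tilde r$. By the definition of $\ZZ$, it is also invariant under $M(\ZZ)$. So it carries a covariant representation of $(L^\infty(\Omega,\mu),G)$. The resulting representation $\Pi_0$ of $C_0(S)\rtimes G$ contains $\Pi$, and its restriction $\tilde r|_{\HH_0}$ has kernel $I$. Now apply Lemma~\ref{lem:descent} and Proposition~\ref{prop:ind} to $\Pi_0$.
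\end{proof}

\subsection{Passing to an Orbit}

The orbit of $x$ need not be locally closed, so we need one more step to place the limit triple over $x$. Let $z\in X$, and let $S'$ and $\Sigma'$ be the spaces associated with the $G$-space $G/G_z$. The natural map $\iota\colon S'\to S$ is continuous and injective, so it is a Borel isomorphism onto its image.

We say that a representation $\Pi=M\rtimes U$ of $C_0(S)\rtimes G$ \emph{lives over $G\cdot z$} if $M(1_{\iota(S')})=1$. In that case $M'(f)=M(f\circ\iota^{-1})$ and $U$ define a representation $\Pi'$ of $C_0(S')\rtimes G$ with the same commutant as $\Pi$.

\begin{lemma}\label{lem:orbit}
Suppose that $\Pi$ lives over $G\cdot z$ and has a restriction $r$. Then $\Pi'$ has a restriction $r'$, and $\iota$ maps $\supp r'$ into $\supp r$. If $G$ is exact and $\Pi$ is tempered, then $\Pi'$ is tempered.
\end{lemma}

\begin{proof}
Let $F'\in C_c(\Sigma')$ be supported over a compact set $A\subset S'$. Choose $F\in C_c(\Sigma)$ agreeing with $F'$ over $\iota(A)$, and put $r'(F')=M(1_{\iota(A)})r(F)$. Since \eqref{eq:res} holds for all kernels, $r'(F')\Pi'(a)=\Pi'(F'\cdot a)$. Thus $r'(F')$ is independent of the choices, and $r'$ is a $*$-homomorphism. Cutting $F$ down to small neighborhoods of $\iota(A)$ shows that $\|r'(F')\|\le\sup_\sigma\|F'(\sigma,\cdot)\|_1$. So $r'$ extends to $\cs(\Sigma')$.

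For $F\in C_c(\Sigma)$ and $f\in C_c(S')$ we have $r'(f(F\circ\iota))=M'(f)r(F)$. Given $(\sigma,\rho)\in\supp r'$, choose $f$ with $f(\sigma)=\|f\|_\infty=1$. Then $\|(\iota(\sigma),\rho)(F)\|\le\|r(F)\|$ for all $F$, so $(\iota(\sigma),\rho)\in\supp r$.

For the last assertion, take a dilation of $\Pi$ and cut it down by the spectral projection of $\iota(S')\times Y$. This gives a dilation of $\Pi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Only the necessity of Baggett's condition remains to be proved. Assume \eqref{eq:conv}. This assumption passes to subsequences, so it suffices to find one subsequence satisfying \eqref{eq:baggett}.

Let $\mathcal J$ be the ideal of all $b\in C_0(S)\rtimes G$ with $\|(\Ind t_n)(b)\|\to0$. The irreducible representation $\pi=\Ind(x,G_x,\tau)$ factors through the image of $C_0(X)\rtimes G$ in $(C_0(S)\rtimes G)/\mathcal J$. By \cite[2.10.2]{dix}, there is an irreducible representation $\Pi=M\rtimes U$ of $C_0(S)\rtimes G$ that kills $\mathcal J$ and contains $\pi$ as a representation of $C_0(X)\rtimes G$. Then $\Pi\prec\set{\Ind t_n:n\ge m}$ for every $m$. By Lemma~\ref{lem:res}, $\Pi$ has a restriction $r$, and
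\begin{equation}\label{eq:tails}
\supp r\subset\bigcap_m\overline{\bigcup_{n\ge m}G\cdot t_n}.
\end{equation}
Since each $\rho_n$ is tempered, so is each $\Ind t_n$, and hence so is $\Pi$.

The spectral projection of the part of $S$ over $G\cdot x$ commutes with $\Pi$, and it is the identity on the space of $\pi$. Hence $\Pi$ lives over $G\cdot x$. Form $\Pi'$ as above, with $z=x$. By Lemma~\ref{lem:orbit}, Proposition~\ref{prop:tempered} and Lemma~\ref{lem:single}, there is $t'\in\supp r'$ with $\Pi'\prec\Ind t'$. After translating, we may assume that $t'=(eG_x,H,\rho)$.

Now regard both sides as representations of $C_0(G/G_x)\rtimes G$. Then $\Pi'$ contains the system of imprimitivity induced from $\tau$, while $\Ind t'$ is the one induced from $\Ind_H^{G_x}\rho$. Since $C_0(G/G_x)\rtimes G$ is Morita equivalent to $\cs(G_x)$ via induction, we conclude that $\tau\prec\Ind_H^{G_x}\rho$.

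By Lemma~\ref{lem:orbit}, $(x,H,\rho)\in\supp r$. The space of triples is second countable, so \eqref{eq:tails} provides a subsequence and elements $s_n$ with $s_n\cdot t_n\to(x,H,\rho)$.
\end{proof}

\section{Algebraic Actions}
\label{sec:alg}

For Theorem~\ref{thm:alg} we obtain amenability modulo the subgroups by modifying the space $X$. Reichstein and Youssin used normal crossing models in a similar way to control the stabilizers of generically free actions \cite{ry}. We keep the notation of the theorem, and write $\mathfrak g_x$ for the Lie algebra of $\mathbf G_x$.

\begin{lemma}\label{lem:resolution}
Let $\mathbf X_0\subset\mathbf X$ be a smooth, invariant, locally closed $k$-subvariety of pure dimension on which $d=\dim\mathfrak g_x$ is constant. There is a $\mathbf G$-variety $\widetilde{\mathbf X}$ containing $\mathbf X_0$ as an invariant open subset, together with a proper equivariant morphism $\widetilde{\mathbf X}\to\mathbf X$ extending the inclusion, such that the following holds. For each $z\in\widetilde{\mathbf X}(k)$ there is a closed normal subgroup $R_z$ of $G_z$ such that
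\begin{enumerate}
\item $G_z/R_z$ is amenable, and $R_{s\cdot z}=sR_zs^{-1}$ for $s\in G$;
\item if $z_n\in\mathbf X_0(k)$, $z_n\to z$ and $G_{z_n}\to H$, then $R_z\subset H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $x\mapsto\mathfrak g_x$ is a morphism from $\mathbf X_0$ to the Grassmannian $\operatorname{Gr}_d(\mathfrak g)$. Take the closure of its graph in $\mathbf X\times\operatorname{Gr}_d(\mathfrak g)$, and apply functorial resolution and principalization \cite[Chapter~3]{kol}. We obtain a smooth $\mathbf G$-variety $\widetilde{\mathbf X}$, proper over $\mathbf X$, in which the complement $\mathbf D$ of $\mathbf X_0$ is a simple normal crossing divisor. By construction, $x\mapsto\mathfrak g_x$ extends to a morphism $z\mapsto\mathfrak h_z$ on $\widetilde{\mathbf X}$. Each $\mathfrak h_z$ is a subalgebra of $\mathfrak g$.

Let $R_z$ be the closed subgroup generated by the elements $\exp e$, where $e$ is a nilpotent element of a semisimple $k$-subalgebra of $\mathfrak g_z$. It is normal in $G_z$ and depends equivariantly on $z$. Let $\mathbf L$ be a maximal connected semisimple $k$-subgroup of $\mathbf G_z$. The product of $\mathbf L(k)$ and the $k$-points of the solvable radical has finite index in $G_z$. Also, the unipotent elements of $\mathbf L(k)$ generate a cocompact subgroup of it \cite[\S I.2.3]{mar}. Hence $G_z/R_z$ is amenable.

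For (2), let $\mathfrak l\subset\mathfrak g_z$ be any semisimple $k$-subalgebra, and now let $\mathbf L$ be the corresponding connected group. We claim that $\mathfrak l\subset\mathfrak h_z$. To see this we may work over the algebraic closure of $k$. The group $\mathbf L$ preserves each component of $\mathbf D$ through $z$. It has no nontrivial characters, so it acts trivially on their conormal lines. By complete reducibility, some $\mathbf L$-fixed tangent vector at $z$ is tangent to none of these components. The fixed locus of $\mathbf L$ is smooth, and its tangent space consists of the fixed vectors \cite{ive}. So its component through $z$ is not contained in $\mathbf D$. On the dense open part of this component that lies in $\mathbf X_0$ we have $\mathfrak l\subset\mathfrak g_x=\mathfrak h_x$. The claim follows.

Next we use the stability of semisimple subalgebras, as in \cite{pr}. Consider the scheme of pairs $(\mathfrak h,\varphi)$, where $\mathfrak h$ is a $d$-dimensional subalgebra of $\mathfrak g$ and $\varphi\colon\mathfrak l\to\mathfrak h$ is a homomorphism. The obstruction to lifting $\varphi$ across a small extension of Artin rings lies in $H^2(\mathfrak l,\mathfrak h)$, which vanishes by Whitehead's lemma. So this scheme is smooth over the scheme of subalgebras, and the projection is open on $k$-points.

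Since $\mathfrak g_{z_n}\to\mathfrak h_z$, there are therefore homomorphisms $\varphi_n\colon\mathfrak l\to\mathfrak g_{z_n}$ converging to the inclusion. If $e\in\mathfrak l$ is nilpotent, then so is $\varphi_n(e)$. Thus $\exp\varphi_n(e)\in G_{z_n}$, and these elements converge to $\exp e$. Hence $\exp e\in H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Let $t_n=(x_n,G_{x_n},\rho_n)$ satisfy \eqref{eq:conv}. Again it suffices to find one subsequence satisfying \eqref{eq:baggett}. By Noetherian induction, $\mathbf X$ is a finite union of subvarieties as in Lemma~\ref{lem:resolution}. So we may assume that all $x_n$ lie in one of them. Put $\widetilde X=\widetilde{\mathbf X}(k)$, and regard the $t_n$ as triples for $\widetilde X$.

The map $\widetilde X\to X$ is proper. As in the proof of Theorem~\ref{thm:main}, we get an irreducible representation $\Pi$ of $C_0(S_{\widetilde X})\rtimes G$ that is weakly contained in every tail of $(\Ind t_n)$, contains $\Ind(x,G_x,\tau)$ as a representation of $C_0(X)\rtimes G$, and has a restriction satisfying \eqref{eq:tails}. The $G$-orbits in $\widetilde X$ are locally closed \cite[\S3.1]{zim}. So $\Pi$ lives over a single orbit $G\cdot z$, and we may choose $z$ to lie over $x$.

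Form $\Pi'$ and $r'$ as in Lemma~\ref{lem:orbit}. By Lemma~\ref{lem:resolution}, the spectral measure class $\mu$ of $\Pi'$ is carried by the closed invariant set
\[
\Omega=\set{(gG_z,H)\in S':gR_zg^{-1}\subset H}.
\]
Choose a Borel section $c\colon G/G_z\to G$. Choose also a sequence $(\lambda_j)$ of asymptotically left invariant probability measures on the amenable group $G_z/R_z$. For $\omega=(u,H)\in\Omega$, let $p^j_\omega$ be the image of $\kappa\times\lambda_j$ under
\[
(g,bR_z)\mapsto g\,b^{-1}c(u)^{-1}H .
\]
This map is well defined by the definition of $\Omega$, and $p^j$ is a density. For $s\in G$, put $b_0=c(s\cdot u)^{-1}s\,c(u)\in G_z$. Then
\[
\|s_*p^j_\omega-p^j_{s\cdot\omega}\|\le\|b_0\cdot\lambda_j-\lambda_j\|\to0 .
\]
Thus $(\Omega,\mu)$ is amenable modulo the subgroups.

By Proposition~\ref{prop:ind} and Lemma~\ref{lem:single}, $\Pi'\prec\Ind(eG_z,H,\rho)$ for a triple in $\supp r'$. Using the map $G/G_z\to G/G_x$, regard both sides as representations of $C_0(G/G_x)\rtimes G$. As before, this gives $\tau\prec\Ind_H^{G_x}\rho$. By Lemma~\ref{lem:orbit} and \eqref{eq:tails}, $s_n\cdot t_n\to(z,H,\rho)$ along a subsequence, for suitable $s_n$. Projecting to $X$ gives \eqref{eq:baggett}.
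\end{proof}

\section{The Counterexamples}
\label{sec:counter}

The finite quotients of a nonamenable group approximate it locally, but each of them carries an invariant vector. This phenomenon underlies the examples of Higson, Lafforgue and Skandalis \cite{hls}. If one places these finite orbits in a compact abelian group, their infinite sums produce orbits that are not locally closed. We avoid this by adding a compact group of triangular automorphisms that makes every nonzero orbit open.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Choose a decreasing sequence of normal subgroups $\Gamma_n$ of finite index in $\Gamma$ with trivial intersection. Put
\[
V_n=(\mathbb Z/2)[\Gamma/\Gamma_n],\qquad V=\prod_{n\ge1}V_n,\qquad B_n=\prod_{m\ge n}V_m\subset V.
\]
Let $C$ be the set of additive maps $c\colon V\to V$ such that $(c-1)B_n\subset B_{n+1}$ for all $n$. Each $c$ induces a unipotent automorphism of every finite group $V/B_n$. So $C$ is a compact metrizable group of automorphisms of $V$. It is normalized by the coordinatewise action of $\Gamma$. Let $K=C\rtimes\Gamma$, with $C$ open, and let $N=\widehat V$. Then $N$ is countable and discrete, $K$ acts continuously on $N$, and $\widehat N=V$.

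Let $v\in B_n\setminus B_{n+1}$ and $u\in B_{n+1}$. Choose an additive map $\ell\colon V\to\mathbb Z/2$ that depends only on the $n$th coordinate and has $\ell(v)=1$. Then $1+\ell(\cdot)u$ lies in $C$ and sends $v$ to $v+u$. Thus $C\cdot v=v+B_{n+1}$. It follows that $K\cdot v=\Gamma\cdot v+B_{n+1}$ is a compact open subset of $B_n$. The only other orbit is $\{0\}$.

Let $v_n\in V_n\subset V$ be the basis vector of the identity coset. Comparing $n$th coordinates, we see that $K_{v_n}=C_{v_n}\rtimes\Gamma_n$. Let $\tau_n$ be an irreducible tempered representation of $\Gamma_n$, viewed as a representation of $K_{v_n}$. It is still tempered, because $C_{v_n}$ is compact. This defines $t_n$ and $t_n'$.

Haar measure on $V$ restricts to a finite invariant measure on $K\cdot v_n$. So $\Ind t_n$ has a $K$-invariant unit vector. Each element of $N$ is trivial on $B_n$ for large $n$, and then it acts trivially in $\Ind t_n$. The coefficient of our vector is therefore eventually equal to $1$ on each compact subset of $N\rtimes K$. Hence $\Ind t_n$ converges to the trivial representation $\Ind(0,K,1)$.

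Every conjugate of $K_{v_n}$ is contained in $C\rtimes\Gamma_n$. The cosets of $C$ are open and $\bigcap\Gamma_n$ is trivial. So any subsequential limit $H$ of such conjugates is contained in $C$. Then $H$ is compact, and $\Ind_H^K\rho$ is tempered for every $\rho$. Since $K$ is not amenable, $1\not\prec\Ind_H^K\rho$. This proves (1).

The representations $\Ind t_n'$ are tempered, and the trivial representation of $N\rtimes K$ is not. This proves (2).

Finally, fix $F\in C_c(\Sigma)$. Its support has finite image in $\Gamma$. For large $n$ this image contains no element of $\Gamma_n\setminus\{e\}$. For such $n$ and every $s\in K$, the integrals defining $(s\cdot t_n)(F)$ and $(s\cdot t_n')(F)$ involve only elements of $C$, on which both representations are trivial. So the two operators are the same multiple of the identity, and
\[
\|(s\cdot t_n)(F)\|=\|(s\cdot t_n')(F)\|.
\]
Convergence of triples is determined by these norms, so (3) follows.
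\end{proof}

We end by showing that some hypothesis such as exactness is needed in Theorem~\ref{thm:main}.

\begin{prop}\label{prop:nonexact}
For every countable nonexact group $\Gamma$ there is a countable abelian $\Gamma$-module $L$ such that the conclusion of Theorem~\ref{thm:main} fails for $G=L\rtimes\Gamma$, acting through $\Gamma$ on the one-point compactification $X=\Gamma\cup\{\infty\}$.
\end{prop}

\begin{proof}
Since $\Gamma$ does not have property A, a theorem of Roe and Willett \cite{rw} provides a noncompact operator $d\in\ell^\infty(\Gamma)\rtimes_r\Gamma\subset B(\ell^2(\Gamma))$ whose matrix entries vanish at infinity. Choose a countable invariant group $L$ of unitaries in $\ell^\infty(\Gamma)$ such that $d$ lies in the \cs-algebra generated by $L$ and $\Gamma$. Choose $a\in\cs(G)$ that is mapped to $d$.

Let $\chi_s\in\widehat L$ be evaluation at $s\in\Gamma$, and put $t=(e,L,\chi_e)$. Then $\chi_e$ is tempered, and $\Ind t$ is the natural representation on $\ell^2(\Gamma)$. Modulo the compact operators it kills $c_0(\Gamma)$ but not $a$. So there is $\tau\in\widehat G$ with $\tau(a)\ne0$ and $\Ind(\infty,G,\tau)\prec\Ind t$. Thus \eqref{eq:conv} holds for the constant sequence $t_n=t$.

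A limit of conjugates of $t$ that lies over $\infty$ has the form $(\infty,L,\chi)$, where $\chi=\lim\chi_{s_n}$ and $s_n\to\infty$. The $(g,g')$ entry of $(\Ind_L^G\chi)(a)$ is the limit of the $(gs_n,g's_n)$ entries of $d$, which is zero. Hence $\tau\not\prec\Ind_L^G\chi$, and Baggett's condition fails.
\end{proof}

\end{document}
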